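\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Conv}{\operatorname{Conv}}
\newcommand{\diam}{\operatorname{diam}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Singularities along generalized characteristics]{A multiobjective descent approach to the persistence of singularities along generalized characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For Hamilton--Jacobi equations with a Tonelli Hamiltonian, we determine whether singularities persist along the generalized characteristics of Albano and Cannarsa. Treating the branches of the solution as competing objectives, we prove that every generalized characteristic issued from a singular point is singular at almost every later time. For smooth Hamiltonians, ``almost every'' can be replaced by ``every'' if and only if the space dimension is one or the Hamiltonian is quadratic in the momentum. In all other cases the jump of the gradient can vanish in finite time, and we find the optimal rate, which is logarithmic. Applications are given to stationary equations.
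\end{abstract}

\maketitle

\section*{Introduction}

Throughout the paper, $\Omega$ is an open subset of $\R\times\R^d$, with points $z=(t,x)$. We study the singularities of solutions of
\[
{\rm (HJ)}\qquad \partial_t u+H(t,x,D_xu)=0\quad\text{in }\Omega,
\]
under two standing assumptions.

\smallskip
H0) $H$ is a Tonelli Hamiltonian of class $C^3$ on $\R\times\R^d\times\R^d$: the matrix $H_{pp}$ is positive definite, and $H$ is superlinear in $p$. Its Lagrangian is denoted by $L(z,v)$.

\smallskip
H1) $u$ is a viscosity solution of (HJ) which is locally semiconcave in $(t,x)$, with linear modulus. The word \emph{solution} always has this meaning.

\smallskip
Let $\Pi(z)$ be the projection of the superdifferential $D^+u(z)\subset\R\times\R^d$ onto the second factor, and call $J(z)=\diam\Pi(z)$ the \emph{jump} at $z$. The point $z$ is \emph{singular} if $u$ is not differentiable there, which amounts to $J(z)>0$. A \emph{generalized characteristic} is a Lipschitz curve $\gamma$, with graph in $\Omega$, such that
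\[
{\rm (GC)}\qquad \dot\gamma(t)\in\Conv H_p\big(t,\gamma(t),\Pi(t,\gamma(t))\big)\quad\text{for almost all }t.
\]
These curves go back to Dafermos \cite{Da} for $d=1$, and to Albano and Cannarsa \cite{AC} in general. From a singular point, some solution of (GC) stays singular for a short time \cite{AC}, \cite{CY}. The corresponding global problem is the following.

\smallskip
(P) \emph{If a generalized characteristic is singular at one time, is it singular at all later times?}

\smallskip
It is discussed in the survey \cite[Section 4.2]{CC2}, which quotes \cite[Example 5.6.7]{CS} for a negative answer in general. For regular Tonelli Hamiltonians, the earlier results are of three kinds.

a) The answer is positive for $d=1$ \cite{Da}, and for Hamiltonians which are quadratic in $p$ \cite{ACNS}, \cite{CMS}, \cite{A2}.

b) For general $H$, two larger sets are invariant under (GC): the closure of the singular set (Albano \cite{A1}), and the cut locus of a weak KAM solution (Cannarsa, Cheng, Hong and Wang \cite{CCHW}). See \cite{CH}, \cite{CCHWe} for recent work on the cut locus. Both sets may contain points of differentiability.

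c) More has been proved for particular curves. One global singular arc is constructed from each singular point in \cite{CC1}. Along the \emph{strict} characteristics, which follow a minimal energy selection, the singular times have positive measure in every interval \cite{CCHW}.

In the quadratic case, strict and generalized characteristics coincide. The extension of a) to general Tonelli Hamiltonians is listed as open in \cite[Section 1.5]{CCHW}, where it is phrased for the strict ones. Our subject is the full inclusion (GC). We know of no earlier answer to (P) for smooth nonquadratic Tonelli Hamiltonians in dimension $d\ge2$.

The method comes from Pareto optimization. Attouch, Garrigos and Goudou \cite{AGG} select the element of least norm in the convex hull of the subgradients of several objectives. This direction guarantees a common decrease of all the objectives, and it comes with weights which the dynamic itself produces. They also show that other solutions of the underlying differential inclusion may lose the common decrease. Here the objectives are the Fenchel gaps of the branches of $u$ which meet at a point. We use the best compromise between them, and its endogenous weights, to control curves which do \emph{not} follow that compromise. The results are arranged as follows.

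i) In Section \ref{S1}, we show that the weights chosen at one time give a descent inequality along every Lipschitz curve (Proposition \ref{descent}), and that a solution of (GC) misses the best compromise only at second order (Proposition \ref{second}).

ii) In Theorem \ref{ae}, Section \ref{S2}, we deduce that every generalized characteristic issued from a singular point is singular at almost every later time, and that $\exp(c/J^2)$ is integrable along it for some $c>0$.

iii) In Theorem \ref{main}, Section \ref{S3}, we settle (P) for every smooth Tonelli Hamiltonian: the answer is positive exactly in the cases a). In all other cases, a generalized characteristic can reach a point of differentiability at a time $t_0$, with $J^2$ of order $1/\log(1/(t_0-t))$. Hence the integrability in ii) is of optimal order. For $H=H(p)$ this happens with $C^\infty$ initial data.

iv) Section \ref{S4} gives the consequences for stationary equations and weak KAM solutions.

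\section{The branches of a solution as competing objectives}\label{S1}

We use the following facts from \cite[Chapters 3 and 5]{CS}. The function $u$ is locally Lipschitz. The map $D^+u$ is locally bounded, has closed graph, and reduces to a point exactly where $u$ is differentiable. Locally,
\begin{equation}\label{sc}
u(z')\le u(z)+(q,p)\cdot(z'-z)+C|z'-z|^2\quad\text{for all }(q,p)\in D^+u(z).
\end{equation}
Moreover $D^+u(z)=\Conv D^*u(z)$, where $D^*u(z)$ is the set of limits of gradients at nearby points of differentiability. On $D^*u(z)$ we have $q+H(z,p)=0$, so that $q+H(z,p)\le0$ on $D^+u(z)$.

In Sections \ref{S1} and \ref{S2}, we work in a compact subset of $\Omega$. The positive constants $c,C$ depend on $H$, on the Lipschitz and semiconcavity constants of $u$ near this set, and on a bound for the speed of the curve under consideration.

\subsection{The best compromise}
Introduce the Fenchel gap
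\[
f(z;p,v)=L(z,v)+H(z,p)-p\cdot v\ \ge0.
\]
On bounded sets it is comparable to $|v-H_p(z,p)|^2$ and to $|p-L_v(z,v)|^2$. Each $(q,p)\in D^*u(z)$ provides an objective $v\mapsto f(z;p,v)$.

\begin{definition}
Let $(q^0,p^0)$ be the minimizer of $q+H(z,p)$ over $D^+u(z)$, which is unique by strict convexity in $p$. We set
\[
v^0=H_p(z,p^0),\qquad R(z)=-q^0-H(z,p^0)\ge0 .
\]
\end{definition}

For $H=\frac12|p|^2+V(x)$ and $u$ independent of $t$, the velocity $v^0$ is the element of least norm of $\Pi(z)$, as in \cite{AGG}. In the Hamilton--Jacobi setting this selection is due to \cite{Bo}, \cite{CY}, \cite{KS}, and the minimax property below is known from these works. The optimality condition for $(q^0,p^0)$ reads
\begin{equation}\label{vi}
(q-q^0)+(p-p^0)\cdot v^0\ge0\quad\text{for all }(q,p)\in D^+u(z).
\end{equation}

\begin{proposition}\label{weights}
{\rm i)} For every $(q,p)\in D^*u(z)$, we have $f(z;p,v^0)\le R(z)$.

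{\rm ii)} There are finitely many $(q_i,p_i)\in D^*u(z)$, and weights $\theta_i\ge0$ of sum $1$, such that
\begin{equation}\label{scal}
\sum_i\theta_if(z;p_i,v)=R(z)+f(z;p^0,v)\quad\text{for all }v\in\R^d .
\end{equation}

{\rm iii)} $R$ is upper semicontinuous, $cJ^2\le R\le CJ^2$, and $z$ is singular if and only if $R(z)>0$.
\end{proposition}

\begin{proof}
On $D^*u(z)$ we have $f(z;p,v)=L(z,v)-q-p\cdot v$, and
\[
L(z,v)-q^0-p^0\cdot v=R(z)+f(z;p^0,v).
\]
Thus i) follows from \eqref{vi}, and ii) follows by writing $(q^0,p^0)=\sum\theta_i(q_i,p_i)$. By i), $|p-p^0|^2\le CR$ on $D^*u(z)$, whence $J^2\le CR$. Taking $v=v^0$ in \eqref{scal} gives $R\le CJ^2$. If $J(z)=0$, the relation $q=-H(z,p)$ shows that $D^*u(z)$ is a singleton. Finally, $R$ is upper semicontinuous because $D^+u$ is locally bounded with closed graph.
\end{proof}

\subsection{The excess along a curve}
Given a Lipschitz curve $\gamma$, we write $R(t)=R(t,\gamma(t))$. Following \cite{SA}, \cite{CCHW}, we consider the \emph{excess}
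\[
E(t)=L(t,\gamma(t),\dot\gamma(t))-\frac{d}{dt}u(t,\gamma(t)),
\]
and we denote its mean value over $[s,t]$ by $m(s,t)$. At a time where $\gamma$ and $u(\cdot,\gamma(\cdot))$ are both differentiable, \eqref{sc} applied on both sides gives
\begin{equation}\label{chain}
\frac{d}{dt}u(t,\gamma(t))=q+p\cdot\dot\gamma(t)\quad\text{for all }(q,p)\in D^+u(t,\gamma(t)).
\end{equation}
In particular, almost everywhere,
\begin{equation}\label{exc}
E=R+f(\cdot\,;p^0,\dot\gamma)\ge R\ge0 .
\end{equation}

\begin{proposition}\label{second}
Along a generalized characteristic, $R\le E\le R+CR^2$ almost everywhere.
\end{proposition}

\begin{proof}
Fix a time at which (GC) and \eqref{chain} hold, and let $v=\dot\gamma(t)$. Subtracting \eqref{vi} from the identity $(q-q^0)+(p-p^0)\cdot v=0$, we obtain
\begin{equation}\label{obtuse}
(p-p^0)\cdot(v-v^0)\le0\quad\text{for all }p\in\Pi .
\end{equation}
Write $v=\sum\lambda_jH_p(z,p_j)$, a convex combination with $p_j\in\Pi$. Set $\bar p=\sum\lambda_jp_j$ and $A=H_{pp}(z,p^0)$. By Taylor's formula,
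\[
v-v^0=A(\bar p-p^0)+\zeta,\qquad|\zeta|\le CJ^2\le CR .
\]
Take the scalar product with $A^{-1}(v-v^0)$, and use \eqref{obtuse} with $p=\bar p$. This gives $|v-v^0|^2\le CR|v-v^0|$. Therefore $f(z;p^0,v)\le CR^2$, and \eqref{exc} concludes the proof.
\end{proof}

\subsection{A descent property}
We now freeze the weights of Proposition \ref{weights} at a time $s$, and use them to average one inequality for each branch.

\begin{proposition}\label{descent}
There is $\delta>0$ such that, along any Lipschitz curve as above,
\begin{equation}\label{des}
R(s)\le\big(1+C(t-s)\big)\,m(s,t)\quad\text{whenever }0<t-s\le\delta .
\end{equation}
\end{proposition}

\begin{proof}
Set $h=t-s$ and $z=(s,\gamma(s))$. For $\delta$ small, all the curves below stay in a neighborhood of $z$ where \eqref{sc} holds.

\emph{One branch.} Let $p\in\Pi(z)$. Let $\xi$ be the solution of the Euler--Lagrange equation with $\xi(s)=\gamma(s)$, whose momentum $\pi=L_v(\tau,\xi,\dot\xi)$ satisfies $\pi(s)=p$. Thus $\dot\pi=L_x(\tau,\xi,\dot\xi)$. Put
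\[
\Delta(\tau,v)=f(\tau,\xi(\tau);\pi(\tau),v),\qquad y=\gamma-\xi,\qquad N=\int_s^t|\dot y|^2 .
\]
Then $\sup|y|^2\le hN$ and $\int_s^t|y||\dot y|\le hN$. The curve $\xi+y(t)$ ends at $\gamma(t)$, and its excess is nonnegative by \eqref{exc}. Together with \eqref{sc} and Taylor's formula in $x$, this yields
\begin{align*}
u(t,\gamma(t))&\le u(s,\gamma(s)+y(t))+\int_s^tL(\tau,\xi+y(t),\dot\xi)\,d\tau\\
&\le u(z)+\pi(t)\cdot y(t)+\int_s^tL(\tau,\xi,\dot\xi)\,d\tau+ChN .
\end{align*}
On the other hand,
\[
L(\tau,\gamma,\dot\gamma)\ge L(\tau,\xi,\dot\xi)+\pi\cdot\dot y+\dot\pi\cdot y+\Delta(\tau,\dot\gamma)-C|y||\dot y|-C|y|^2 .
\]
Integrate and subtract. Since $\Delta(\tau,\dot\gamma)\ge c|\dot y|^2$, we obtain
\begin{equation}\label{one}
\int_s^tE\ge(1-Ch)\int_s^t\Delta(\tau,\dot\gamma(\tau))\,d\tau .
\end{equation}

\emph{Averaging.} Apply this to the momenta $p_i$ of \eqref{scal}, which gives $\xi_i$ and $\Delta_i$. Fix $\tau\in[s,t]$, and let $v=\dot\gamma(\tau)$ and $\tilde v=v-\dot\xi_1(\tau)+\dot\xi_1(s)$. The Euler--Lagrange vector field is of class $C^1$, so
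\[
v-\dot\xi_i(\tau)=\tilde v-\dot\xi_i(s)+r_i,\qquad|r_i|\le Ch|p_i-p_1|\le Ch\sqrt{R(s)} .
\]
Now $\Delta_i(\tau,v)$ is the value at $v-\dot\xi_i(\tau)$ of the quadratic form
\[
\int_0^1(1-r)L_{vv}\big(\tau,\xi_i(\tau),(1-r)\dot\xi_i(\tau)+rv\big)\,dr .
\]
This form changes by $O(h)$ when $(\tau,v)$ is replaced by $(s,\tilde v)$. Consequently,
\[
\Delta_i(\tau,v)\ge(1-Ch)f(z;p_i,\tilde v)-ChR(s).
\]
By \eqref{scal}, it follows that $\sum\theta_i\Delta_i(\tau,v)\ge(1-Ch)R(s)$. Averaging \eqref{one} with the weights $\theta_i$ gives $m(s,t)\ge(1-Ch)R(s)$, which proves \eqref{des} for $\delta$ small.
\end{proof}

\subsection{An example}\label{example}
Let $d=2$, and suppose that $H(p)=\frac12|p|^2+\frac12p_1p_2^2$ near $0$. For small $r>0$, the function $u=-r|x_2|-\frac12r^2t$ is a solution. On $\{x_2=0\}$ we have $\Pi=\{0\}\times[-r,r]$, $v^0=0$ and $R=\frac12r^2$. The image of $\Pi$ under $H_p$ is an arc of a parabola, so (GC) allows every velocity $(w,0)$ with $0\le w\le R$. The corresponding excess is $R+\frac12w^2$. Thus the order $R^2$ in Proposition \ref{second} is attained. Section \ref{S3} will exploit this small drift along the shock.

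\section{Persistence at almost every time}\label{S2}

The proof rests on the rising sun lemma of F.~Riesz \cite{Ri}, which we recall in the form we need.

\begin{lemma}\label{sun}
Let $E\in L^\infty(a,b)$, with mean values $m(s,t)$, and suppose that $m(a,t)\ge\lambda$ for all $t\in(a,b]$. Set
\[
U_\lambda=\{s\in(a,b):\ m(s,t)<\lambda\text{ for some }t\in(s,b]\}.
\]
Then $U_\lambda$ is open, and $E\ge\lambda$ almost everywhere outside $U_\lambda$. Each component $(\alpha,\beta)$ of $U_\lambda$ satisfies $m(\alpha,\beta)=\lambda$, and $m(s,\beta)<\lambda$ for $\alpha<s<\beta$.
\end{lemma}

\begin{proof}
The first two claims follow from continuity and from Lebesgue's differentiation theorem. Put $F(t)=\int_a^t(E-\lambda)$. Since $\alpha,\beta\notin U_\lambda$, we have $F\ge F(\alpha)$ on $[\alpha,b]$ and $F\ge F(\beta)$ on $[\beta,b]$. Let $s\in(\alpha,\beta)$. A minimum point of $F$ on $[s,b]$ is not in $U_\lambda$, so it lies in $[\beta,b]$. Hence $F(\beta)<F(s)$. Letting $s\downarrow\alpha$ gives $F(\beta)=F(\alpha)$.
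\end{proof}

\begin{theorem}\label{ae}
Assume {\rm H0), H1)}. Let $\gamma:[a,T]\to\R^d$ be a generalized characteristic such that $(a,\gamma(a))$ is singular. Then $(t,\gamma(t))$ is singular for almost every $t\in[a,T]$. More precisely, for some $c>0$,
\begin{equation}\label{expint}
M:=\int_a^T\exp\Big(\frac{c}{J(t,\gamma(t))^2}\Big)\,dt<+\infty .
\end{equation}
\end{theorem}

\begin{remark}
By Jensen's inequality, the mean value of $J^2$ over any interval $I\subset[a,T]$ is at least $c/\log(M/|I|)$. So the jump cannot vanish faster than logarithmically.
\end{remark}

\begin{proof}[Proof of Theorem \ref{ae}]
Combining Propositions \ref{second} and \ref{descent}, we find $C_0$ such that, for almost every $s$ and all $t\in(s,T]$ with $t-s\le\delta$,
\begin{equation}\label{key}
E(s)\le m(s,t)\Big(1+C_0\big(t-s+m(s,t)\big)\Big).
\end{equation}
Decrease $\delta$ so that $C_0\delta\le\frac14$ and the factor in \eqref{des} is at most $2$. We first work on $[a,b]$, with $b=\min(a+\delta,T)$, and run an iteration of John--Nirenberg type \cite{JN}.

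Set $\lambda_0=\min\{R(a)/2,\,1/(4C_0)\}>0$. By \eqref{des}, Lemma \ref{sun} applies to every $\lambda\in(0,\lambda_0]$. With \eqref{key}, it gives
\begin{equation}\label{level}
\int_{U_\lambda}E=\lambda|U_\lambda|,\qquad E\le\lambda\big(1+C_0(|U_\lambda|+\lambda)\big)\ \text{ a.e. on }U_\lambda .
\end{equation}
Define
\[
\eta_k=C_0(2^{-k}\delta+\lambda_k)\le\tfrac12,\qquad\lambda_{k+1}=(1-\eta_k)\lambda_k .
\]
We claim that $|U_{\lambda_k}|\le2^{-k}\delta$. This is clear for $k=0$. If it holds for $k$, the function $(1+\eta_k)\lambda_k-E$ is nonnegative almost everywhere on $U_{\lambda_k}$, by \eqref{level}. Its integral over $U_{\lambda_k}$ is $\eta_k\lambda_k|U_{\lambda_k}|$. Its integral over the subset $U_{\lambda_{k+1}}$ is $2\eta_k\lambda_k|U_{\lambda_{k+1}}|$. Hence $|U_{\lambda_{k+1}}|\le\frac12|U_{\lambda_k}|$, as claimed.

Next,
\[
\frac1{\lambda_{k+1}}\le\frac{1+2\eta_k}{\lambda_k}=\frac{1+2^{1-k}C_0\delta}{\lambda_k}+2C_0,
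\]
so that $1/\lambda_k\le e\,(1/\lambda_0+2C_0k)$. Since $|\{E<\lambda_k\}|\le2^{-k}\delta$, we obtain $E>0$ almost everywhere and, for $c_0=1/(4eC_0)$,
\[
\int_a^be^{c_0/E}\,dt\le\delta e^{c_0/\lambda_0}+\delta\sum_{k\ge0}2^{-k}e^{c_0/\lambda_{k+1}}<+\infty .
\]
As $E\le CJ^2$, this proves \eqref{expint} on $[a,b]$. If $b<T$, we can pick a singular time in $(a+\delta/2,b)$ and start again, with the same $\delta$ and $c_0$. Finitely many steps cover $[a,T]$.
\end{proof}

\section{Extinction of a singularity in finite time}\label{S3}

\subsection{Statement of the result}

\begin{theorem}\label{main}
Let $H$ satisfy {\rm H0)} and be of class $C^\infty$. The following properties are equivalent:

{\rm i)} for every open set $\Omega$ and every solution in $\Omega$, each generalized characteristic issued from a singular point is singular at all later times;

{\rm ii)} $d=1$, or $H(z,\cdot)$ is a polynomial of degree two for every $z$.

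\noindent More precisely, let $d\ge2$ and $H_{ppp}(t_0,x_0,p_0)\ne0$. There exist a solution $u$ near $(t_0,x_0)$, and a generalized characteristic $\gamma\in C^1([t_0-\delta,t_0])$ with $\gamma(t_0)=x_0$, such that $u$ is differentiable at $(t_0,x_0)$ and
\begin{equation}\label{rate}
\frac{c}{\log\frac1{t_0-t}}\le J(t,\gamma(t))^2\le\frac{C}{\log\frac1{t_0-t}}\qquad\text{for }t_0-\delta\le t<t_0 .
\end{equation}
If $H$ depends only on $p$, then $u$ can be taken to be the global solution of a Cauchy problem whose initial datum is concave, Lipschitz and of class $C^\infty$.
\end{theorem}

\begin{remark}
Under \eqref{rate}, the integral \eqref{expint} diverges when the constant in the exponent is large. Thus neither ``almost every'' nor the exponent $2$ can be improved in Theorem \ref{ae}.
\end{remark}

The implication ii) $\Rightarrow$ i) is the known case a) of the introduction, and we include a short proof. Under ii), the set $H_p(z,\Pi(z))$ is convex. So $\dot\gamma=H_p(z,p)$ for some $(q,p)\in D^+u(z)$, and \eqref{chain} gives $E=-q-H(z,p)\le R$. Hence $E=R$ almost everywhere. Fix $t$ and put $\mu(h)=m(t-h,t)$. By \eqref{des}, $\mu'=(R(t-h)-\mu)/h\le C\mu$ for almost all small $h$. By upper semicontinuity, $\limsup_{h\to0}\mu(h)\le R(t)$. Therefore $R(t-h)\le CR(t)$ for $h\le\delta$, and i) follows.

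It remains to construct $u$ and $\gamma$. The guiding picture is as follows. A drift as in Section \ref{example}, of size comparable to $R$, allows $R$ to decrease exponentially with the distance covered by the \emph{velocity}, when the velocity moves in a favorable direction. We let the velocity run along a convergent spiral of infinite length, and compress this motion into a finite time. The proof is divided into five stages.

\subsection{The spiral and the time scale}
Translate $(t_0,x_0)$ to the origin. The substitution
\[
u(t,x)=p_0\cdot x-tH(0,p_0)+\tilde u\big(t,S(x-tH_p(0,p_0))\big),
\]
with $S$ an invertible matrix, preserves the form of (HJ) and of (GC). With a suitable $S$, we may thus assume that $p_0=0$ and that $H_0=H(0,\cdot)$ satisfies
\[
H_0(0)=0,\qquad H_0'(0)=0,\qquad H_0''(0)=I,\qquad H_0'''(0)\ne0 .
\]
Let $L_0=L(0,\cdot)$. Fix a small closed ball $B=\{|p|\le r_0\}$ on which $\frac12I\le H_0''\le2I$. By the method of characteristics, there is a smooth function $\varphi(z,p)$, defined for $z$ near $0$ and $p$ near $B$, such that
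\begin{equation}\label{phi}
\varphi_t+H(z,\varphi_x)=0,\qquad\varphi(0,x,p)=p\cdot x .
\end{equation}

There is an orthonormal pair $e,n$ with $H_0'''(0)[e,e,n]\ne0$. Otherwise the cubic form $H_0'''(0)[e,e,e]$ would be constant on the unit sphere, which is connected since $d\ge2$; being odd, it would vanish. Identify the plane spanned by this pair with $\mathbb C$. On its unit circle, the function
\[
K(n)=H_0'''(0)[in,in,n]
\]
is odd and not identically zero. Choose $\varepsilon\in(0,1)$, and a smooth nonzero function $\chi$ on the circle, with $0\le\chi\le1$ and $K\le-16\varepsilon$ on the support of $\chi$. Let $2\kappa>0$ be the mean value of $\varepsilon\chi$. For $s\ge1$, define
\begin{gather*}
V(s)=s^{-1}e^{is^2/2},\qquad n(s)=ie^{is^2/2},\qquad P(s)=L_0'(V(s)),\\
\rho(s)=\exp\int_1^s\big(\kappa-\varepsilon\chi(n(\tau))\big)\,d\tau,\qquad w(s)=\varepsilon\chi(n(s))\rho(s).
\end{gather*}
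Then $V'=n+O(s^{-2})$, $V''=O(s)$, $\rho'=\kappa\rho-w$ and $\rho''=O(s\rho)$. An integration by parts in the variable $\tau^2/2$ gives $\log\rho(s)=-\kappa s+O(1)$. In particular, for some $C_1\ge1$,
\begin{equation}\label{rho}
\rho(s+h)\le C_1\rho(s)\ \ (h\ge0),\qquad\rho(s+h)\ge\rho(s)/C_1\ \ (0\le h\le1).
\end{equation}
Set $\Lambda=200\,C_1^3/\kappa$, and define the time scale and the curve by
\[
t(s)=-\exp\Big(-\Lambda\int_1^s\frac{d\tau}{\rho(\tau)}\Big),\qquad\psi=t'>0,\qquad\gamma(t(s))=-\int_s^\infty V\psi\,d\tau,\qquad\gamma(0)=0 .
\]
The curve $\gamma$ is of class $C^1$ on $[-1,0]$, with $\dot\gamma(t(s))=V(s)$. For $s\ge2$,
\begin{equation}\label{log}
\frac{c}{\rho(s)}\le\log\frac1{|t(s)|}\le\frac{C}{\rho(s)} .
\end{equation}
Write $z(s)=(t(s),\gamma(t(s)))$. Each derivative of $z$, including $z$ itself, is $O(e^{Cs}|t(s)|)$, hence $O(\rho^N)$ for every $N$. From now on $s\ge s_0$, where $s_0$ is large enough for all the estimates below, and $o(1)$ refers to $s\to\infty$.

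\subsection{Estimates on the branches}
For $p\in B$, define
\[
W(p,s)=f\big(z(s);\varphi_x(z(s),p),V(s)\big)-\rho(s),\qquad W_0(p,s)=f(0;p,V(s))-\rho(s).
\]
The difference $W-W_0$ and all its derivatives are $O(\rho^N)$ for every $N$, uniformly on $B$. By the choice of $B$,
\begin{equation}\label{quad}
\tfrac14|p-P(s)|^2\le f(0;p,V(s))\le|p-P(s)|^2 .
\end{equation}
Since $|P(s)|=(1+o(1))/s$, it follows that
\begin{equation}\label{loc}
W(p,s)\le0\quad\Longrightarrow\quad|p-P(s)|\le3\sqrt{\rho(s)}\ \text{ and }\ \frac1{2s}\le|p|\le\frac2s<\frac{r_0}2 .
\end{equation}
We also need the quantity
\begin{equation}\label{sigma}
\sigma(p,s):=-\frac{\partial_sW(p,s)}{\kappa\rho(s)}=1+\frac{(p-P(s))\cdot V'(s)-w(s)}{\kappa\rho(s)}+o(1).
\end{equation}
We call $(p,s)$ an \emph{entry pair} if $s>s_0$, $W(p,s)=0$ and $\sigma(p,s)>\frac14$.

\begin{lemma}\label{entry}
If $(p,s)$ is an entry pair, then

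{\rm i)} $W(p,\tau)>0$ for $s_0\le\tau<s$;

{\rm ii)} $\int_s^{s'}W(p,\tau)\psi(\tau)\,d\tau<0$ for $s<s'\le\infty$.
\end{lemma}

\begin{proof}
For $|\tau-s|\le s^{-2}$, \eqref{loc} gives $|P(\tau)-p|=O(s^{-2})$. Hence, on this interval,
\begin{equation}\label{conv}
\partial_\tau^2W(p,\tau)=L_0''(V)[V',V']+(P(\tau)-p)\cdot V''-\rho''+o(1)=1+o(1).
\end{equation}

i) For $s-s^{-2}\le\tau<s$, the claim follows from \eqref{conv} and $\partial_sW(p,s)<0$. For $\tau<s-s^{-2}$, considering separately $s\le2\tau$ and $s>2\tau$, we have
\[
|V(\tau)-V(s)|\ge\frac1\tau-\frac1s\ge\frac1{8\tau^4}.
\]
If $W(p,\tau)\le0$, then \eqref{loc} and \eqref{rho} give $|V(\tau)-V(s)|\le C\sqrt{\rho(\tau)}$. This is impossible for $s_0$ large.

ii) Write $\rho=\rho(s)$. We first check that
\begin{equation}\label{par}
W(p,s+h)\le-\tfrac14\kappa\rho h+10h^2\qquad\text{for all }h\ge0 .
\end{equation}
For $h\le s^{-2}$ this follows from \eqref{conv}. For $h>s^{-2}$ we have $3\sqrt\rho\le h$ and $\kappa\rho\le h$. Since $|P'|\le2$, \eqref{quad} gives $W(p,s+h)\le(3\sqrt\rho+2h)^2\le9h^2$, and \eqref{par} follows.

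The right-hand side of \eqref{par} is first negative, then positive. So it suffices to show that its integral against $\psi(s+h)\,dh$ over $(0,\infty)$ is negative. Put $G(h)=t(s+h)/t(s)$. By \eqref{rho},
\[
G(h)\le e^{-\Lambda h/(C_1\rho)}\ \ (h\ge0),\qquad G(h)\ge e^{-C_1\Lambda h/\rho}\ \ (0\le h\le1).
\]
Integrating by parts, the integral in question, divided by $|t(s)|$, equals
\[
-\frac{\kappa\rho}4\int_0^\infty G\,dh+20\int_0^\infty hG\,dh\le-\frac{\kappa\rho^2}{8C_1\Lambda}+\frac{20C_1^2\rho^2}{\Lambda^2}.
\]
This is negative by the choice of $\Lambda$.
\end{proof}

\subsection{Admissibility of the velocity}
The next lemma is where $H_0'''(0)\ne0$ is used. Set
\[
\Gamma_s=\{p\in B:\ W(p,s)=0,\ \sigma(p,s)\ge\tfrac12\},\qquad\Pi_s=\Conv\varphi_x(z(s),\Gamma_s).
\]

\begin{lemma}\label{adm}
For $s$ large, $\diam\Pi_s\ge\frac12\sqrt{\rho(s)}$ and $V(s)\in\Conv H_p(z(s),\Pi_s)$.
\end{lemma}

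\begin{proof}
We omit the argument $s$. Consider the compact convex set
\[
\mathcal C=\{p\in B:\ W_0(p,s)\le0,\ (p-P)\cdot V'\ge w-\tfrac14\kappa\rho\}.
\]
Since $d\ge2$, each extreme point $p$ of $\mathcal C$ satisfies $W_0(p,s)=0$. As $W_0(P,s)=-\rho$, convexity shows that the slope of $W_0$ at $p$, along the ray from $P$, is at least $\sqrt\rho/3$. Hence $W(\cdot,s)$ has a zero on this ray at distance $O(\rho^2)$ from $p$. By \eqref{sigma}, this zero belongs to $\Gamma_s$. Since $\varphi_x(z(s),p)=p+O(\rho^2)$, we conclude that
\begin{equation}\label{near}
\text{every point of $\mathcal C$ is at distance $O(\rho^2)$ from $\Pi_s$.}
\end{equation}
Put $\hat p=P+wV'/|V'|^2=P+O(\rho)$. By \eqref{quad}, $\mathcal C$ contains the half-ball
\begin{equation}\label{half}
\{\hat p+y:\ |y|\le\tfrac12\sqrt\rho,\ y\cdot V'\ge0\}.
\end{equation}
With \eqref{near}, this proves the first claim.

Suppose that the second claim fails along a sequence $s\to\infty$. By separation and \eqref{near}, there are unit vectors $\zeta=\zeta(s)$ such that
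\begin{equation}\label{sep}
\zeta\cdot\big(H_0'(p)-H_0'(P)\big)\ge-O(\rho^2)\quad\text{for all }p\in\mathcal C .
\end{equation}
If $w=0$, the point $p=P-\frac18\kappa\rho\zeta$ belongs to $\mathcal C$. The left-hand side of \eqref{sep} is then $-(\frac18\kappa+o(1))\rho$, which is impossible for large $s$.

So we may assume that $w>0$, and hence $K(n)\le-16\varepsilon$. Apply \eqref{sep} on the half-ball \eqref{half}, and divide by $\sqrt\rho$. We find that $\zeta\cdot y\ge-o(1)$ for all unit vectors $y$ with $y\cdot V'\ge0$. Therefore $\zeta=n+o(1)$. Now let $e=iV'/|V'|=in+o(1)$, and average \eqref{sep} over the two points $\hat p\pm\frac12\sqrt\rho\,e$ of $\mathcal C$. The terms which are linear in $e$ cancel, and Taylor's formula gives the value
\[
(1+o(1))\,w+\tfrac18\rho\,K(n)+o(\rho)\le(-\varepsilon+o(1))\rho .
\]
This contradicts \eqref{sep}.
\end{proof}

\subsection{A smooth family of additive constants}
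We shall define $u$ as the minimum of the branches $\varphi(\cdot,p)$, each raised by a constant depending on $p$. Set
\[
Q(p,s)=-\int_s^\infty W(p,\tau)\psi(\tau)\,d\tau,\qquad g(s)=-\int_s^\infty\big(L(z(\tau),V(\tau))-\rho(\tau)\big)\psi(\tau)\,d\tau .
\]
By \eqref{phi}, the derivative of $\varphi(z(s),p)$ in $s$ is $\big(L(z,V)-\rho-W\big)\psi$. Since $\varphi(0,p)=0$ at $z=0$, we obtain
\begin{equation}\label{Q}
\varphi(z(s),p)=g(s)-Q(p,s).
\end{equation}

\begin{lemma}\label{cost}
There is a function $a\in C^\infty(B)$, with $a(0)=0$ and $a>0$ elsewhere, such that $a(p)\ge Q(p,s)$ for all $p\in B$ and $s\ge s_0$. Equality holds if $s\ge s_0+1$ and $p\in\Gamma_s$.
\end{lemma}

\begin{proof}
We glue two majorants of $Q$. The first is $a_0(p)=e^{-1/|p|^2}$, with $a_0(0)=0$. Indeed $W\ge-\rho\ge-1$, and by \eqref{loc}, $W(p,\tau)<0$ requires $p\ne0$ and $\tau\ge1/(2|p|)$. Hence $Q(0,s)\le0$ and, for $p\ne0$,
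\[
Q(p,s)\le\big|t\big(\max\{s_0,1/(2|p|)\}\big)\big|\le a_0(p),
\]
because $|t(\tau)|\le e^{-4\tau^2}$ for $\tau\ge s_0$, by \eqref{log}.

For the second, let $U$ be the set of those $p$ which belong to an entry pair $(p,s(p))$. By Lemma \ref{entry} i), $s(p)$ is the first zero of $W(p,\cdot)$, so it is unique. By the implicit function theorem, $U$ is open and $s(\cdot)$ is smooth on $U$. Since $\partial_sQ=W\psi$, Lemma \ref{entry} shows that
\[
a_1(p):=Q(p,s(p))=\max_{s\ge s_0}Q(p,s)>0\qquad(p\in U).
\]

Take a smooth function $\alpha:\R\to[0,1]$, equal to $0$ on $(-\infty,\frac13]$ and to $1$ on $[\frac12,\infty)$. Define
\[
\vartheta(p)=\alpha\big(\sigma(p,s(p))\big)\,\alpha\big(s(p)-s_0\big)\ \text{ on }U,\qquad\vartheta=0\ \text{ elsewhere}.
\]
If $p_k\to p\ne0$ with $\vartheta(p_k)\ne0$, then $s(p_k)$ is bounded by \eqref{loc}, and a limit of $(p_k,s(p_k))$ is an entry pair. Thus $p\in U$, and $\vartheta$ is smooth on $B\setminus\{0\}$. The function
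\[
a=a_0+\vartheta\,(a_1-a_0)
\]
has all the required properties, except possibly smoothness at $0$.

To check this last point, let $p\in U$ and $s=s(p)$, so that $s$ is comparable to $1/|p|$. Each partial derivative of $W$ is bounded by a power of $s$, while $|\partial_sW|\ge\frac14\kappa\rho\ge ce^{-\kappa s}$. By implicit differentiation, each derivative of $s(\cdot)$ and of $\vartheta$ is $O(e^{Cs})$, with $C$ depending on the order. Each partial derivative of $Q$ is $O(e^{Cs}|t(s)|)$, and $|t(s)|\le e^{-4s^2}$. Each derivative of $a_0$ is $O(e^{-c/|p|^2})$. Consequently $a$ and all its derivatives tend to $0$ as $p\to0$, and $a\in C^\infty(B)$.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}
Let $b\ge0$ be a continuous convex function on $B$, which is smooth in the interior, vanishes for $|p|\le r_0/2$, and whose gradient blows up at the boundary. For $z$ near $0$, define
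\begin{equation}\label{u}
u(z)=\min_{p\in B}\big\{\varphi(z,p)+a(p)+b(p)\big\}.
\end{equation}
As a minimum of a compact family of smooth functions, $u$ is semiconcave, and $D^+u(z)$ is the convex hull of the gradients $D_z\varphi(z,p)$ at the minimizers $p$ \cite[Section 3.4]{CS}. By \eqref{phi}, $u$ satisfies (HJ) wherever it is differentiable. For a semiconcave function and a convex Hamiltonian, this implies that $u$ is a viscosity solution \cite[Section 5.3]{CS}.

Let $s\ge s_0+1$. By \eqref{Q}, the expression minimized at $z(s)$ is
\[
g(s)+\big(a(p)-Q(p,s)\big)+b(p).
\]
By Lemma \ref{cost} and \eqref{loc}, every $p\in\Gamma_s$ is a minimizer. Hence $\Pi(z(s))\supset\Pi_s$. Lemma \ref{adm} then shows that $\gamma$ is a generalized characteristic on $[t(s_0+1),0]$, and that $J(z(s))\ge\frac12\sqrt{\rho(s)}$.

Conversely, a minimizer $p$ satisfies $Q(p,s)=a(p)$. So $Q(p,\cdot)$ has a maximum at $s$, and $W(p,s)=0$. By \eqref{loc}, $J(z(s))\le7\sqrt{\rho(s)}$. Together with \eqref{log}, these two bounds give \eqref{rate}.

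At $z=0$, the expression minimized is $a+b$, whose only minimizer is $p=0$. Thus $u$ is differentiable at the origin.

Finally, suppose that $H=H(p)$. Then $\varphi=p\cdot x-tH(p)$, and \eqref{u} is a formula of Hopf type \cite{Ho}. It defines a concave Lipschitz solution on all of $\R\times\R^d$. For $T$ large, $TH+a+b$ has a positive definite Hessian in the interior of $B$, and its gradient blows up at the boundary. The minimizer at $(-T,x)$ is therefore unique, interior, and a smooth function of $x$. Hence $u(-T,\cdot)\in C^\infty(\R^d)$, and $u$ is the Lipschitz viscosity solution with this initial datum. \qed

\section{Stationary equations}\label{S4}

A solution of $H(x,Du)=0$ is a time-independent solution of (HJ). The inclusion (GC) is invariant under changes of the space coordinates, and the proof of Theorem \ref{ae} is local. So that theorem applies on manifolds. Recall that $x$ is a \emph{cut point} of a weak KAM solution if no calibrated curve, that is, no curve with zero excess, starts from $x$ and runs for a positive time.

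\begin{corollary}
Let $u$ be a weak KAM solution for a $C^3$ Tonelli Hamiltonian on a closed manifold. Every generalized characteristic issued from a cut point is singular at almost every positive time.
\end{corollary}

\begin{proof}
If there were no singular time in some interval $(0,t)$, Proposition \ref{second} would give $E=0$ there, and the curve would be calibrated. So there are arbitrarily small singular times, and Theorem \ref{ae} applies from each of them.
\end{proof}

For this class of curves, \cite{CCHW} gives invariance of the cut locus. The corollary shows that almost all the cut points visited are true singularities. In the other direction, we have the following.

\begin{corollary}
For every $k\ge3$, there are a smooth Tonelli Hamiltonian $F$ on $\R^k$, independent of the position, and a concave Lipschitz solution of $F(Du)=0$ on $\R^k$, with a generalized characteristic which goes from a singular point to a point of differentiability.
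\end{corollary}

\begin{proof}
Take $u$ and $\gamma$ from Theorem \ref{main}, with $d=k-1$ and a nonquadratic $H(p)$. The function $e^{q+H(p)}-1$ has a positive definite Hessian. Add to it a smooth, convex, superlinear function which vanishes on a neighborhood of all the supergradients of $u$, and call the sum $F(q,p)$. Then $u$ solves $F(Du)=0$.

On $D^+u(z)$, we have $F'(q,p)=e^{q+H(p)}(1,H'(p))$, and the scalar factor lies in $[e^{-R(z)},1]$. Hence, for almost every $t$, there is $\lambda(t)\in[e^{-R(t)},1]$ such that
\[
\lambda(t)\,(1,\dot\gamma(t))\in\Conv F'\big(D^+u(t,\gamma(t))\big).
\]
The largest such $\lambda(t)$ is measurable. After a bi-Lipschitz change of parameter, $(t,\gamma(t))$ is thus a generalized characteristic for $F$.
\end{proof}

\section{Conclusion, perspectives}

The endogenous weights of the best compromise between the branches control every solution of (GC), up to an error of second order. This error is too small to remove a singularity on a set of times of positive measure. It is large enough to remove it at one time, as soon as $d\ge2$ and the Hamiltonian is not quadratic in the momentum.

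Several questions remain. We do not know which null sets can occur as the set of regular times, and in particular whether it can be uncountable. The function $a$ of Lemma \ref{cost} is flat at the origin, so the construction says nothing about analytic data. For Hamiltonians depending on $(t,x)$ our counterexample is local, and we have not realized it as a weak KAM solution on a closed manifold. Finally, Propositions \ref{second} and \ref{descent} use third derivatives of $H$, and it would be interesting to find the optimal rate for Hamiltonians of class $C^2$.

\begin{thebibliography}{99}

\bibitem{A1} P. Albano, Propagation of singularities for solutions of Hamilton--Jacobi equations, J. Math. Anal. Appl. 411 (2014), 684--687.

\bibitem{A2} P. Albano, Global propagation of singularities for solutions of Hamilton--Jacobi equations, J. Math. Anal. Appl. 444 (2016), 1462--1478.

\bibitem{AC} P. Albano, P. Cannarsa, Propagation of singularities for solutions of nonlinear first order partial differential equations, Arch. Ration. Mech. Anal. 162 (2002), 1--23.

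\bibitem{ACNS} P. Albano, P. Cannarsa, K. T. Nguyen, C. Sinestrari, Singular gradient flow of the distance function and homotopy equivalence, Math. Ann. 356 (2013), 23--43.

\bibitem{AGG} H. Attouch, G. Garrigos, X. Goudou, A dynamic gradient approach to Pareto optimization with nonsmooth convex objective functions, J. Math. Anal. Appl. 422 (2015), 741--771.

\bibitem{Bo} I. A. Bogaevsky, Discontinuous gradient differential equations and trajectories in the calculus of variations, Sb. Math. 197 (2006), 1723--1751.

\bibitem{CC1} P. Cannarsa, W. Cheng, Generalized characteristics and Lax--Oleinik operators: global theory, Calc. Var. Partial Differential Equations 56 (2017), no. 5.

\bibitem{CC2} P. Cannarsa, W. Cheng, Singularities of solutions of Hamilton--Jacobi equations, arXiv:2101.02075.

\bibitem{CCHW} P. Cannarsa, W. Cheng, J. Hong, K. Wang, Variational construction of singular characteristics and propagation of singularities, arXiv:2409.00961.

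\bibitem{CCHWe} P. Cannarsa, W. Cheng, J. Hong, W. Wei, On the cut locus of Hamilton--Jacobi equations I: structure and propagation via the touching approach, arXiv:2609.02879.

\bibitem{CMS} P. Cannarsa, M. Mazzola, C. Sinestrari, Global propagation of singularities for time dependent Hamilton--Jacobi equations, Discrete Contin. Dyn. Syst. 35 (2015), 4225--4239.

\bibitem{CS} P. Cannarsa, C. Sinestrari, Semiconcave Functions, Hamilton--Jacobi Equations, and Optimal Control, Birkh\"auser, 2004.

\bibitem{CY} P. Cannarsa, Y. Yu, Singular dynamics for semiconcave functions, J. Eur. Math. Soc. 11 (2009), 999--1024.

\bibitem{CH} W. Cheng, J. Hong, Recent progress in generalized Hamiltonian gradient flow: Singularities, arXiv:2605.04658.

\bibitem{Da} C. M. Dafermos, Generalized characteristics and the structure of solutions of hyperbolic conservation laws, Indiana Univ. Math. J. 26 (1977), 1097--1119.

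\bibitem{Ho} E. Hopf, Generalized solutions of non-linear equations of first order, J. Math. Mech. 14 (1965), 951--973.

\bibitem{JN} F. John, L. Nirenberg, On functions of bounded mean oscillation, Comm. Pure Appl. Math. 14 (1961), 415--426.

\bibitem{KS} K. Khanin, A. Sobolevski, On dynamics of Lagrangian trajectories for Hamilton--Jacobi equations, Arch. Ration. Mech. Anal. 219 (2016), 861--885.

\bibitem{Ri} F. Riesz, Sur un th\'eor\`eme de maximum de MM. Hardy et Littlewood, J. London Math. Soc. 7 (1932), 10--13.

\bibitem{SA} T. Str\"omberg, F. Ahmadzadeh, Excess action and broken characteristics for Hamilton--Jacobi equations, Nonlinear Anal. 110 (2014), 113--129.

\end{thebibliography}

\end{document}
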